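\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks=true]{hyperref}

\swapnumbers
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbS}{\mathbb{S}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\Om}{\Omega}
\newcommand{\ep}{\varepsilon}
\newcommand{\de}{\delta}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\mr}{\mathring}
\newcommand{\one}{\mathbf{1}}
\newcommand{\sd}{\mathbin{\triangle}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\abs}[1]{\lvert #1\rvert}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
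\DeclareMathOperator{\id}{id}

\begin{document}

\title[Sharp stability of the Minkowski inequality]{Sharp stability of the Minkowski inequality for non-convex domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the Minkowski inequality between the total mean curvature and the boundary area of an outward minimising domain in $\bbR^{n+1}$, $n\geq 2$, and bound the volume distance to a ball by the square root of the deficit. The exponent is optimal and the constant depends on the dimension alone. The result covers all starshaped mean convex domains, with no bound on curvature, diameter or inradius, and it extends to arbitrary smooth domains through their minimising hull. The proof rests on a speed estimate for the weak inverse mean curvature flow which needs no pointwise control of the initial surface, and on a rigidity estimate for nearly umbilical hypersurfaces which need not be graphs.
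\end{abstract}

\maketitle

\section{Introduction}

Minkowski's inequality states that balls have the least total mean curvature among convex bodies of given surface area. If $\Om\subset\bbR^{n+1}$, $n\geq 2$, is smooth and convex and $\abs{\partial\Om}=\abs{\bbS^n}R^n$, then
\begin{equation}\label{MI}
\int_{\partial\Om}H\geq n\abs{\bbS^n}R^{n-1},
\end{equation}
and only balls give equality. Here $H$ is the sum of the principal curvatures and $\abs{\cdot}$ denotes volume or area. As with every sharp geometric inequality, one would like to know how far $\Om$ can be from a ball when \eqref{MI} is almost an equality. For the isoperimetric inequality the definitive answer is due to Fusco/Maggi/Pratelli \cite{FMP}: the volume of the symmetric difference to a ball is bounded by a dimensional constant times the square root of the deficit.

Convexity is not needed in \eqref{MI}. By a \emph{domain} we mean a nonempty bounded open set with smooth boundary, not necessarily connected. It is \emph{outward minimising} if no domain containing it has smaller boundary area. Such domains satisfy $H\geq0$, and they include all starshaped domains with $H\geq 0$. Guan/Li \cite{GL} proved \eqref{MI} in the starshaped mean convex class. Huisken observed that the weak inverse mean curvature flow \cite{HI} gives it for outward minimising domains, see Freire/Schwartz \cite{FS}, and Agostiniani/Fogagnolo/Mazzieri \cite{AFM} gave a proof in all dimensions by nonlinear potential theory. For recent extensions in other directions see \cite{Li,LL}.

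Much less is known about stability. For convex bodies one can expand the support function in spherical harmonics, see Groemer/Schneider \cite{GS}. Without convexity there are results for small perturbations of the sphere by Glaudo \cite{Gl} and VanBlargan/Wang \cite{VW}. There is also an estimate of the Hausdorff distance for starshaped domains by Scheuer \cite{Sch}, whose exponent deteriorates with the dimension and whose constant depends on curvature bounds. To our knowledge it has remained open whether the analogue of \cite{FMP} holds in the non-convex classes above, even with a worse exponent. We prove that it does.

\begin{thm}\label{main}
Let $n\geq 2$ and let $\Om\subset\bbR^{n+1}$ be an outward minimising domain with $\abs{\partial\Om}=\abs{\bbS^n}R^n$. Then there is a ball $B$ of radius $R$ such that, with $C=C(n)$,
\begin{equation}\label{eq:main}
\frac{\abs{\Om\sd B}}{\abs{B}}\leq C\left(\frac{1}{n\abs{\bbS^n}R^{n-1}}\int_{\partial\Om}H-1\right)^{\frac12}.
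\end{equation}
\end{thm}

\begin{rem}
\begin{enumerate}[(i)]
\item The exponent is optimal. For the ellipsoid with semi-axes $1+s,1,\dots,1$ the left hand side is at least of order $\abs{s}$. The deficit is smooth in $s$, nonnegative and zero at $s=0$, and hence it is $O(s^2)$.
\item The Hausdorff distance cannot be controlled in this class, as one sees by adding a tiny distant ball to the unit ball.
\item The theorem fails for $n=1$, where \eqref{MI} is an identity for convex curves.
\end{enumerate}
\end{rem}

For an arbitrary domain we put
\[
\abs{\bbS^n}R(\Om)^n=\inf\{\abs{\partial E}\colon E\supset\Om\text{ is a domain}\},\qquad
\de(\Om)=\frac{\int_{\partial\Om}H_+}{n\abs{\bbS^n}R(\Om)^{n-1}}-1,
\]
and we let $\Om^*$ be the strictly minimising hull of $\Om$, see \cite[Sec.~1]{HI}. The inequality $\de(\Om)\geq0$, with $\abs{H}$ in place of $H_+=\max(H,0)$, is the extended Minkowski inequality of \cite{AFM}. It is stable as well.

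\begin{thm}\label{main-2}
Let $n\geq 2$ and let $\Om\subset\bbR^{n+1}$ be any domain. Then there is a ball $B$ of radius $R(\Om)$ such that, with $C=C(n)$,
\[
\frac{\abs{\Om^*\sd B}}{\abs{B}}\leq C\de(\Om)^{\frac12}.
\]
\end{thm}

The hull is needed here, because spherical shells have $\de(\Om)=0$. We also obtain the sharp stability of the quermassintegral inequalities which compare a curvature integral with the area. Let $H_k$ be the $k$-th elementary symmetric polynomial of the principal curvatures, normalised to be $1$ on $\bbS^n$. A domain is $k$-convex if $H_1,\dots,H_k\geq0$, and starshaped if $\ip{x}{\nu}>0$ on its boundary for some choice of origin.

\begin{cor}\label{main-3}
Let $1\leq k\leq n-1$ and let $\Om\subset\bbR^{n+1}$ be a starshaped $k$-convex domain with $\abs{\partial\Om}=\abs{\bbS^n}R^n$. Then there is a ball $B$ of radius $R$ such that
\[
\frac{\abs{\Om\sd B}}{\abs{B}}\leq C(n)\left(\frac{1}{\abs{\bbS^n}R^{n-k}}\int_{\partial\Om}H_k-1\right)^{\frac12}.
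\]
\end{cor}

The inequalities between two higher curvature integrals are not treated here.

Our strategy comes from the work of Sahjwani/Scheuer \cite{SS} on horospherically convex domains in hyperbolic space, which builds on \cite{Sch}. Along a suitable flow, the deficit bounds a space-time integral of the traceless second fundamental form $\mr A$. A theorem on nearly umbilical hypersurfaces makes most time slices almost round, and estimates which do not depend on initial curvature values allow one to work close to time zero.

Both ingredients have to be replaced in our setting. First, the inverse mean curvature flow only controls $\int\abs{\mr A}^2/H$, which is too weak for the estimates of De~Lellis/M\"uller \cite{DM} and De~Rosa/Gioffr\`e \cite{DG}. We prove a substitute for hypersurfaces which are close to a sphere merely in the sense of enclosed volume. The flow itself supplies this closeness, by an induction backwards from large times; flows are used for a similar reduction to a local problem in \cite{DEFFL}. Second, the speed $1/H$ is unbounded and the weak flow may jump. Huisken/Ilmanen \cite{HI2} proved $1/H\leq Ct^{-1/2}$ for small times, with a constant depending on the starshapedness. We prove an integral version in which the deficit replaces starshapedness. Finally, a single good time slice, chosen as in \cite{SS}, only yields the exponent $1/4$. To reach $1/2$ we use all dyadic time scales at once.

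Section~\ref{Prelim} collects the tools. The estimates for the flow are in Section~\ref{sec:flow}, the estimate for nearly umbilical hypersurfaces is in Section~\ref{sec:umb}, and the two are combined in Section~\ref{sec:proof}.

\section{Preliminaries}\label{Prelim}

Throughout, $n\geq2$, and $C$ denotes constants depending only on $n$. We write $D$ for the Euclidean derivative, $\nabla$ for the connection of a hypersurface, $\nu$ for the outward normal and $A$ for the Weingarten operator. For a measurable set $E\subset\bbR^{n+1}$ let
\[
\alpha(E)=\inf_{z\in\bbR^{n+1}}\abs{E\sd B_1(z)}.
\]
The following quantity measures how far a hypersurface is from a unit sphere in terms of curvature.

\begin{defn}
Let $M$ be the boundary of a domain and $\la>0$ a continuous function on $M$. The \emph{defect} of $(M,\la)$ is
\begin{align*}
\cD(M,\la)&=\int_M\min\left(\frac{\abs{A-\la\id}^2}{\la},\abs{A-\la\id}\right)\\
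&\quad+\big\lvert\abs{M}-\abs{\bbS^n}\big\rvert+\left(\int_MH-n\abs{\bbS^n}\right)_+.
\end{align*}
\end{defn}

We use the inverse mean curvature flow with speed $n/H$, so that spheres have radius proportional to $e^t$. Accordingly, the functions below are those of \cite{HI} divided by $n$.

\begin{thm}[Huisken/Ilmanen]\label{weak flow}
Let $\Om\subset\bbR^{n+1}$ be a domain. There exist a proper, locally Lipschitz function $u\colon\bbR^{n+1}\setminus\Om\to[0,\infty)$, positive numbers $\ep_i\to0$ and $r_i\to\infty$, and functions $v_i\in C^\infty(\overline{B}_{r_i}\setminus\Om)$ with the following properties.
\begin{enumerate}[(i)]
\item We have $v_i=0$ on $\partial\Om$, $\sup\abs{v_i-u}\to0$, and
\begin{equation}\label{flow}
\dv\left(\frac{Dv_i}{\sqrt{\abs{Dv_i}^2+\ep_i^2}}\right)=n\sqrt{\abs{Dv_i}^2+\ep_i^2}.
\end{equation}
\item The set $\Om\cup\{u=0\}$ coincides with $\Om^*$ up to a null set.
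\item The oscillation of $u$ on $\partial B_r$ tends to zero as $r\to\infty$.
\end{enumerate}
\end{thm}

For (i) see \cite[Thm.~3.1]{HI} and its proof. The convergence there is locally uniform, and we let $r_i$ grow slowly enough to make it uniform. For (ii) see \cite[Thm.~1.3, Property~1.4]{HI}, and for (iii) see \cite[Lemma~7.1]{HI}. All our curvature computations take place on the smooth functions $v_i$, so singularities of the weak flow cause no restriction on $n$.

We also need the Sobolev inequality of Michael/Simon \cite{MS}. For Lipschitz functions $f\geq0$ on a closed hypersurface $M$ it reads
\begin{equation}\label{MS}
\left(\int_Mf^q\right)^{\frac1q}\leq C\int_M(\abs{\nabla f}+\abs{H}f),\qquad q=\frac{n}{n-1}.
\end{equation}

The last tool is a linear estimate of Korn type. For $b\in\bbR^{n+1}$ let $b^\top=b-\ip{b}{\theta}\theta$, $\theta\in\bbS^n$. We write $\|F\|$ for the total variation of a measure $F$.

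\begin{lemma}\label{Korn}
Let $V$ be an integrable tangent vector field and $\La$ an integrable function on $\bbS^n$. Suppose that $\nabla V-\La\id=F_1+F_2$ as distributions, where $F_1$ is a finite measure and $F_2\in L^2$. Then there is $b\in\bbR^{n+1}$ such that for all $y>0$
\begin{align*}
\|V-b^\top\|_{L^1}&\leq C(\|F_1\|+\|F_2\|_{L^2}),\\
\abs{\{\abs{\La+\ip{b}{\theta}}>y\}}&\leq C\left(y^{-1}\|F_1\|+y^{-2}\|F_2\|_{L^2}^2\right).
\end{align*}
\end{lemma}

\begin{proof}
The operator $LV=\nabla V-\frac1n(\dv V)\id$ has injective symbol, since for $n\geq2$ a matrix of rank one is not a multiple of the identity. If $\nabla V=\mu\id$, the Ricci identity gives $\nabla\mu=-V$, so that $V-\mu\theta$ is constant. Hence $\ker L=\{b^\top\colon b\in\bbR^{n+1}\}$.

Suppose first that the data are smooth, let $F=F_1+F_2$, and let $b^\top$ be the $L^2$-projection of $V$ onto $\ker L$. Then $LV$ is the traceless part $\mr F$ of $F$, and
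\[
V-b^\top=Q\mr F,\qquad n(\La+\ip{b}{\theta})=\dv Q\mr F-\tr F,
\]
where $Q=(L^*L)^{-1}L^*$ is a classical pseudodifferential operator of order $-1$. Such an operator is bounded on $L^1$. The operator $\dv Q$ has order zero, so it is bounded on $L^2$ and of weak type $(1,1)$, see \cite[Ch.~13, Sec.~5]{Ta}. This gives both estimates.

In general we average the data over $\mathrm{SO}(n+1)$ against a smooth approximate identity. This preserves the equation and does not increase the norms of $F_1$ and $F_2$. The averages of $V$ and $\La$ converge in $L^1$, and hence the vectors $b$ converge as well.
\end{proof}

\section{New a priori estimates for the regularised flow}\label{sec:flow}

In this section $\Om$ is a domain with $R(\Om)=1$, and $\de$ is any number with $\de\geq\de(\Om)$. We drop the index $i$ from $v_i$, $\ep_i$ and all quantities derived from them. The symbol $o(1)$ refers to the limit $i\to\infty$, with $\Om$, time intervals and cut-off functions kept fixed. Put
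\[
\Om_t=\Om\cup\{u\leq t\},\qquad E_t=\Om\cup\{v<t\},\qquad M_t=\{v=t\}.
\]
For bounded $t$ and large $i$ these sets lie in a fixed ball. By Sard's theorem almost every $t>0$ is a regular value of all $v_i$. We only consider $M_t$ for such $t$, and then $E_t$ is a domain with boundary $M_t$. Define
\begin{gather*}
w=\sqrt{\abs{Dv}^2+\ep^2},\qquad \xi=\frac{Dv}{w},\qquad P=\id-\xi\otimes\xi,\\
S=\frac1wP^{\frac12}D^2v\,P^{\frac12},\qquad \mr S=S-wP,\qquad J=nw\xi-\frac{PDw}{w}.
\end{gather*}
Then \eqref{flow} reads $\dv\xi=\tr S=nw$, and we have
\begin{equation}\label{basic}
w\geq\ep,\qquad 1-\abs{\xi}^2=\frac{\ep^2}{w^2},\qquad wPDv=\ep^2\xi.
\end{equation}
For $\ep=0$ the quantities $\xi,w,S,\mr S$ would be $\nu,H/n,A,\mr A$.

\begin{lemma}\label{identities}
The solutions of \eqref{flow} satisfy
\begin{gather}
\dv(e^{-nv}\xi)=ne^{-nv}\frac{\ep^2}{w},\qquad \dv(wP)=-nw^2\xi,\label{ev-1}\\
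\dv\left(\frac{PDw}{w}\right)=\abs{S}^2+n\ip{\xi}{Dw},\label{ev-2}\\
\dv\left(e^{-(n-1)v}\Big(J+(n+1)\frac{\ep^2}{w}\xi\Big)\right)\leq e^{-(n-1)v}\big(C\ep^2-\abs{\mr S}^2\big).\label{ev-3}
\end{gather}
On $\partial\Om$ and on $M_t$ we have $\ip{J}{\nu}=\abs{\xi}^2H$.
\end{lemma}

\begin{proof}
We have $Dw=D^2v\,\xi$ and $D\xi=w^{-1}PD^2v$. The identities \eqref{ev-1} follow from \eqref{basic} and $wP=w\id-Dv\otimes\xi$. Since $D_\xi\xi=PDw/w$ and $\tr((D\xi)^2)=\abs{S}^2$, equation \eqref{ev-2} is the identity $\dv(D_\xi\xi)=\tr((D\xi)^2)+D_\xi\dv\xi$.

With $\beta=wS(\xi,\xi)=\ep^2w^{-2}\ip{\xi}{Dw}$ we compute
\begin{equation}\label{beta}
\begin{aligned}
\dv J&=n^2w^2-\abs{S}^2,&\ip{J}{Dv}&=n\abs{Dv}^2-\beta,\\
\abs{\mr S}^2&=\abs{S}^2-nw^2+2\beta+\ep^4w^{-2},\quad&\dv(\ep^2w^{-1}\xi)&=n\ep^2-\beta.
\end{aligned}
\end{equation}
Hence $\dv J-(n-1)\ip{J}{Dv}\leq-\abs{\mr S}^2+(n+1)\beta+C\ep^2$, and the last identity in \eqref{beta} removes $\beta$. This proves \eqref{ev-3}. Along a hypersurface on which $v$ is constant, $\xi$ is normal, and so $\ip{J}{\nu}=\ip{\xi}{\nu}(\dv\xi-\ip{D_\nu\xi}{\nu})=\abs{\xi}^2H$.
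\end{proof}

The next two lemmas are the familiar area growth and monotonicity along the flow \cite{HI,FS}, in a form adapted to \eqref{flow}.

\begin{lemma}\label{area}
For every $L>0$ we have, as $i\to\infty$,
\[
\int_{\partial\Om}\ip{\xi}{\nu}\to\abs{\bbS^n},\qquad \int_0^L\big\lvert e^{-nt}\abs{M_t}-\abs{\bbS^n}\big\rvert\,dt\to0,\qquad \int_{\{v\leq0\}}w\to0.
\]
Moreover $u(x)-\log\abs{x}\to0$ as $\abs{x}\to\infty$.
\end{lemma}

\begin{proof}
Let $a=\int_{\partial\Om}\ip{\xi}{\nu}$. By \eqref{ev-1}, $e^{-nt}\int_{M_t}\abs{\xi}=a+o(1)$ uniformly for $t\leq L$. The coarea formula and \eqref{basic} give
\[
\int_0^L\int_{M_t}(1-\abs{\xi})\,dt\leq\ep\abs{E_L}=o(1).
\]
Thus $e^{-nt}\abs{M_t}-a\to0$ in $L^1(0,L)$. We have $\abs{M_t}\geq\abs{\bbS^n}$, and averaging over short intervals $(0,\tau)$ gives $\liminf a\geq\abs{\bbS^n}$. On the other hand $\dv\xi>0$ implies $\limsup a\leq\abs{\partial E}$ for every domain $E\supset\Om$. This proves the first two claims. The third follows by letting $t\to0$ in
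\[
n\int_{\{v<t\}}w=\int_{M_t}\abs{\xi}-a=(e^{nt}-1)\abs{\bbS^n}+o(1).
\]

Let $\overline\Om\subset B_r$. By \eqref{ev-1}, $a\leq\int_{\partial B_r}e^{-nv}$, whence $\min_{\partial B_r}u\leq\log r$. The function $v$ has no interior maximum. So if $t>\max_{\partial B_r}u$, then $B_r\subset E_t$ and $\abs{M_t}\geq\abs{\bbS^n}r^n$ for large $i$. It follows that $\max_{\partial B_r}u\geq\log r$. Now use Theorem~\ref{weak flow}(iii).
\end{proof}

Since $w\leq\abs{Dv}+\ep$, Lemma~\ref{area} and the coarea formula give
\begin{equation}\label{coarea}
\int_Ug(v)w\leq\int_0^\infty g(t)\abs{M_t\cap U}\,dt+o(1)
\end{equation}
for every bounded Borel function $g\geq0$ which vanishes for large $t$, uniformly over Borel subsets $U$ of the domain of $v$.

\begin{lemma}\label{dissipation}
Uniformly for $t\leq L$ there holds
\begin{equation}\label{monotone}
e^{-(n-1)t}\int_{M_t}\abs{\xi}^2H+\int_{\{v<t\}}e^{-(n-1)v}\abs{\mr S}^2\leq n\abs{\bbS^n}(1+\de)+o(1).
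\end{equation}
Furthermore
\begin{equation}\label{S-bound}
\int_{\{v<L\}}e^{-(n-1)v}\abs{\mr S}^2\leq n\abs{\bbS^n}\de+o(1).
\end{equation}
In particular $\de(\Om)\geq0$.
\end{lemma}

\begin{proof}
Integrate \eqref{ev-3} over $\{v<t\}$. The flux of $\ep^2\xi/w$ is nonnegative on $M_t$ and at most $\ep\abs{\partial\Om}$ on $\partial\Om$. As $\abs{\xi}^2H\leq H_+$, we obtain \eqref{monotone}.

Take $0\leq\zeta_0\in C_c^\infty((0,1))$ with integral $1$, let $s>L$ and put $\zeta(t)=e^{-(n-1)t}\zeta_0(t-s)$. Integration by parts gives
\[
\int\zeta(v)\beta=\int\frac{\ep^2}{w}\dv(\zeta(v)\xi)=\ep^2\int\big(n\zeta(v)+\zeta'(v)\abs{\xi}^2\big)=o(1).
\]
Hence, by the coarea formula and \eqref{beta},
\[
\int\zeta(t)\int_{M_t}\abs{\xi}^2H\,dt=n\int\zeta(v)\abs{Dv}^2+o(1)\geq n\int\zeta(u)\abs{Du}^2+o(1).
\]
Here we used the lower semicontinuity of the Dirichlet integral of $G(v)$, where $G'=\sqrt\zeta$. By Lemma~\ref{area}, $u(e^sx)-s\to\log\abs{x}$ locally uniformly in $\bbR^{n+1}\setminus\{0\}$ as $s\to\infty$. Rescaling and using lower semicontinuity again, we get
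\[
\liminf_{s\to\infty}\int\zeta(u)\abs{Du}^2\geq\int\zeta_0(\log\abs{x})\abs{x}^{-n-1}\,dx=\abs{\bbS^n}.
\]
To obtain \eqref{S-bound}, integrate \eqref{monotone} against $\zeta_0(t-s)\,dt$ and let first $i$ and then $s$ tend to infinity.
\end{proof}

\begin{cor}\label{D-bound}
Let $\cD(t)$ be the defect of $e^{-t}M_t$ with respect to $\la(e^{-t}x)=e^tw(x)$. Then for every $s\geq0$
\[
\int_s^{s+5}\cD(t)\,dt\leq C\de+o(1).
\]
\end{cor}

\begin{proof}
On tangent vectors of $M_t$ the bilinear form $S$ equals $\abs{\xi}A$. Therefore
\[
\abs{\xi}\abs{A-w\id}\leq K:=\abs{\mr S}+\sqrt n\,\ep.
\]
The coarea factor is $\abs{Dv}=w\abs{\xi}$, and $w\leq2\ep$ wherever $\abs{\xi}<\frac12$. Distinguishing this case from $\abs{\xi}\geq\frac12$, we find
\[
\min\left(\frac{\abs{A-w\id}^2}{w},\abs{A-w\id}\right)\abs{Dv}\leq2K^2+2\ep K.
\]
Under rescaling, the first term of the defect acquires the factor $e^{-(n-1)t}$, so it is controlled by \eqref{S-bound}. The second term is controlled by Lemma~\ref{area}. For the third we use \eqref{monotone} and
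$(1-\abs{\xi}^2)\abs{H}\abs{Dv}\leq C\ep K$.
\end{proof}

We come to the main estimate of this section. It bounds the volume swept out at high speed, including jumps, by the area
\[
m(t)=\abs{M_t\cap\{e^vw<\tfrac12\}}
\]
of the fast part of the hypersurface. The quadratic weight in the proof is related to the one used by Kwong/Miao \cite{KM}.

\begin{lemma}\label{speed}
Let $\cB$ be a ball of radius $e^6$, let $0<h\leq1$ and let $\zeta\colon\bbR\to[0,1]$ be smooth, constant on $(-\infty,0]$ and zero on $[4,\infty)$. Suppose that $\zeta(0)=0$ or that $\Om$ is outward minimising. Then
\begin{align*}
\int_{\{e^vw<\frac12\}}\zeta(v)&\leq C\int\zeta(v)\big(\abs{\mr S}^2+\one_{\cB^c}\big)\\
&\quad+C\int_0^4\left(\frac{\zeta}{h}+h(\zeta')_+\right)m\,dt+Ch\zeta(0)+o(1).
\end{align*}
\end{lemma}

\begin{proof}
At the expense of the constant we may assume $h\leq h_0$, where $h_0=h_0(n)<e^{-4}/2$ is small. Choose $\phi\geq0$ smooth with $D^2\phi=-\id$ in $\cB$ and $\|\phi\|_{C^2(\bbR^{n+1})}\leq C$. We write $\zeta$ for $\zeta(v)$ and put
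\[
\Phi=\phi\zeta,\qquad\psi=\left(\frac1w-\frac1h\right)_+,\qquad I=\int\zeta w\psi=\int\zeta\Big(1-\frac wh\Big)_+.
\]
If $\zeta(0)=0$, no boundary terms occur below. Otherwise $H\geq0$ on $\partial\Om$ and $\abs{\partial\Om}=\abs{\bbS^n}$, so that $\int_{\partial\Om}(1-\abs{\xi}^2)\to0$ by Lemma~\ref{area}.

Multiply \eqref{ev-2} by $\Phi G(w)$, where $G$ is Lipschitz and nonincreasing with $0\leq G\leq\one_{(-\infty,h)}$, and integrate by parts. The term $-\Phi G'(w)\ip{PDw}{Dw}/w$ is nonnegative and can be dropped. On $\partial\Om\cap\{w<h\}$, Lemma~\ref{identities} gives
\[
-\frac{\ip{PDw}{\nu}}{w}=\abs{\xi}^2H-nw\ip{\xi}{\nu}\geq-nh
\]
whenever $H\geq0$. Letting $G$ increase to $\one_{(-\infty,h)}$, we arrive at
\begin{equation}\label{Kato}
\int\ip{wPD\Phi}{D\psi}\leq\int_{\{w<h\}}\Phi\abs{S}^2-n\int\Phi\ip{\xi}{D(h-w)_+}+Ch\zeta(0).
\end{equation}

We integrate by parts once more on each side. By \eqref{basic} and \eqref{ev-1} we have $wPD\Phi=\zeta wPD\phi+\ep^2\phi\zeta'\xi$ and
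\begin{align*}
\dv(wPD\Phi)&=\zeta w\big(\tr(PD^2\phi)-nw\ip{\xi}{D\phi}\big)\\
&\quad+\ep^2\big(2\zeta'\ip{\xi}{D\phi}+\phi w(\zeta''\abs{\xi}^2+n\zeta')\big).
\end{align*}
Since $\psi\leq1/w\leq1/\ep$, the second line contributes $o(1)$. So does the boundary term, because $P\nu=(1-\abs{\xi}^2)\nu$ on $\partial\Om$. In $\cB$ we have $-\tr(PD^2\phi)=\tr P\geq n$. Thus the left hand side of \eqref{Kato} is at least
\[
(n-Ch)I-C\int\zeta\one_{\cB^c}+o(1).
\]
On $\{w<h\}$ we have $\abs{S}^2\leq2\abs{\mr S}^2+Chw$. Moreover
\[
\dv(\Phi\xi)=\phi w(n\zeta+\zeta'\abs{\xi}^2)+\zeta\ip{\xi}{D\phi}.
\]
Thus the right hand side of \eqref{Kato} is at most
\[
C\int\zeta\abs{\mr S}^2+Ch\int_{\{w<h\}}(\zeta+(\zeta')_+)w+ChI+Ch\zeta(0).
\]
For small $h_0$ the terms $ChI$ can be absorbed, and we obtain a bound for $I$. Finally
\[
\int_{\{e^vw<\frac12\}}\zeta\leq2I+\frac2h\int_{\{e^vw<\frac12\}}\zeta w.
\]
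As $w<h$ and $v\leq4$ imply $e^vw<\frac12$, the claim follows from \eqref{coarea}.
\end{proof}

\begin{cor}\label{short time}
Let $s\geq0$, $0<\tau\leq1$ and let $\cB$ be a ball of radius $e^6$. Then
\[
\abs{e^{-s}(\Om_{s+\tau}\setminus\Om_s)}\leq C\big(\sqrt\tau+\de+\abs{e^{-s}\Om_{s+4}\setminus\cB}\big).
\]
If $s=0$ and $\Om$ is outward minimising, the same bound holds for $\abs{\Om_\tau\setminus\Om}$.
\end{cor}

\begin{proof}
Let $s=0$ and $0<\tau'<\tau$. Choose $\zeta$ supported in $(0,2\tau)$ with $\zeta=1$ on $[\tau',\tau]$ and $\int(\zeta')_+=1$. Apply Lemma~\ref{speed} with $h=\sqrt\tau$, using $m(t)\leq\abs{M_t}$, Lemma~\ref{area} and \eqref{S-bound}. By \eqref{coarea}, the integral of $\zeta(v)$ over $\{e^vw\geq\frac12\}$ is at most $C\tau+o(1)$. As $i\to\infty$ we get
\[
\int\zeta(u)\leq C(\sqrt\tau+\de+\abs{\Om_4\setminus\cB}),
\]
and we let $\tau'\to0$. For the last statement take $\zeta$ nonincreasing, equal to $1$ on $(-\infty,\tau]$ and zero on $[2\tau,\infty)$.

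For $s>0$ replace $v$ by $v(e^sx)-s$ and $\ep$ by $e^s\ep$. This leaves \eqref{flow}, the limit of $e^{-nt}\abs{M_t}$ and the integral in \eqref{S-bound} unchanged. Nothing else was used when $\zeta$ vanishes on $(-\infty,0]$.
\end{proof}

\section{An estimate for nearly umbilical hypersurfaces}\label{sec:umb}

This section does not involve the flow. It will be essential that the exponent $p$ below is strictly larger than $1/2$.

\begin{prop}\label{umbilic}
There are $\eta=\eta(n)>0$ and $p=p(n)\in(\frac12,1)$ with the following property. Let $E$ be a domain with $\alpha(E)\leq\eta$, let $\la>0$ be continuous on $M=\partial E$ and put $d=\cD(M,\la)$. Then
\[
\alpha(E)\leq C\sqrt d,\qquad\int_M\abs{\la-1}\leq C(\sqrt d+d),\qquad\abs{\{\la<\tfrac12\}}\leq C(d^p+d).
\]
\end{prop}

\begin{proof}
Put $N=A-\la\id$. The definition of $d$ and the Cauchy--Schwarz inequality give
\begin{equation}\label{N}
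\int_{\{\abs{N}>\la\}}\abs{N}\leq d,\qquad\int_U\abs{N}\leq d+\left(d\int_U\la\right)^{\frac12}\quad\text{for }U\subset M.
\end{equation}
As $n\la\leq H+\sqrt n\abs{N}$, we get $\abs{M}+\int_M\la\leq C(1+d)$. Once $\eta$ is fixed, this settles the case $d>\eta$. So let $d\leq\eta\leq1$. The constants below do not depend on $\eta$. From \eqref{N} we now obtain $\int_M\abs{N}\leq C\sqrt d$, then $\int_M(\la-1)\leq C\sqrt d$, and hence
\begin{equation}\label{Z-1}
Z:=\int_M\abs{\la-1}\leq2\int_M(1-\la)_++C\sqrt d\leq C.
\end{equation}

\emph{Step 1: Choice of the centre.} Translate $M$ so that
\[
Y:=\int_Mf,\qquad f=\min(\abs{\nu-x},1),
\]
is as small as possible, and put $\cE=\int_Mf^2\leq Y$. Write
\[
r=\abs{x},\qquad\theta=\frac xr,\qquad c=\ip{\nu}{\theta},\qquad\nu'=\nu-c\theta.
\]
Then $\abs{\nu'}\leq f$, $\min(\abs{r-1},1)\leq f$ and $1-c\leq2f^2$. We claim that
\begin{equation}\label{Y-small}
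Y\leq C\sqrt\eta.
\end{equation}
It suffices to check this for a translate with $\abs{E\sd B_1}\leq2\eta$. For $W=(2-r)_+x$ the divergence theorem gives $\int_M\ip{W}{\nu}\geq\abs{\bbS^n}-C\eta\geq\abs{M}-C\eta$. For $r\leq2$ we have
\[
1-\ip{W}{\nu}=(r-1)^2+\tfrac12r(2-r)\abs{\nu-\theta}^2.
\]
Hence $f^2\leq C(1-\ip{W}{\nu})$ on all of $M$, and \eqref{Y-small} follows.

\emph{Step 2: Projection to the sphere.} Fix $\chi\in C_c^\infty((\frac14,4))$ with $0\leq\chi\leq1$ and $\chi=1$ on $[\frac12,2]$. Let $M'=M\cap\{\frac14\leq r\leq4\}$. The map $\pi\colon M'\to\bbS^n$, $\pi(x)=\theta$, has signed Jacobian $cr^{-n}$. For a function $\varphi$ on $M'$ we define $[\varphi]\in L^1(\bbS^n)$ by
\[
[\varphi](\theta)=\sum_{x\in\pi^{-1}(\theta)}\operatorname{sgn}(c)\chi(r)\varphi(x).
\]
By the area formula, $\int_{\bbS^n}[\varphi]g=\int_{M'}\chi\varphi\,g(\theta)cr^{-n}$ for bounded $g$.

To differentiate $[\varphi]$, let $K$ be one of the matrices $e_j\otimes e_l-e_l\otimes e_j$, and consider the tangent field
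\[
X=r^{1-n}\big(cK\theta-\ip{K\theta}{\nu'}\theta\big)
\]
on $M'$. It has the form $\ip{U_1}{\nu}U_2-\ip{U_2}{\nu}U_1$ with $U_1=r^{-n-1}x$ and $U_2=Kx$. Therefore
\[
\dv_MX=\ip{(\dv U_2)U_1-(\dv U_1)U_2+D_{U_2}U_1-D_{U_1}U_2}{\nu}=0.
\]
Also $X(\theta)=cr^{-n}K\theta$ and $X(r)=-r^{1-n}\ip{K\theta}{\nu'}$. For smooth $\varphi$ and $g$, the identity $\int_MX(\chi\varphi\,g(\theta))=0$ becomes
\[
-\int_{\bbS^n}[\varphi]\,\nabla_{K\theta}g=\int_{M'}g(\theta)X(\chi\varphi).
\]
Thus the derivative of $[\varphi]$ along the Killing field $K\theta$ is the push-forward under $\pi$ of the measure with density $X(\chi\varphi)$.

We apply this to
\[
[1],\qquad\rho=[r-1],\qquad V=[\nu'],
\]
and we put $\La=[\la r-c]$. Note that $V$ is tangent to $\bbS^n$, and that $f\geq\frac12$ wherever $\chi'\neq0$. We get
\[
X(\chi)=O(f^2),\qquad X(\chi(r)(r-1))=-\chi cr^{-n}\ip{K\theta}{\nu'}+O(f^2).
\]
Since $X(\nu)=\la X+NX$, the component of $X(\chi\nu')$ orthogonal to $\theta$ equals
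\[
\chi(\la r-c)cr^{-n}K\theta+O(\abs{N})+O(f^2).
\]
The fields $K\theta$ span every tangent space of $\bbS^n$. Consequently
\begin{equation}\label{system}
\|\nabla[1]\|+\|\nabla\rho+V\|\leq C\cE,\qquad\nabla V-\La\id=F,
\end{equation}
where $F$ is the push-forward of a density $O(\abs{N})+O(f^2)$ on $M'$.

\emph{Step 3: The graphical part.} Let $G$ be the set of $x\in M'$ with $f(x)<\frac12$ and $\pi^{-1}(\pi(x))=\{x\}$. On $\{f<\frac12\}$ we have $\frac12<r<\frac32$ and $c>\frac12$, so the Jacobian of $\pi$ lies between positive constants. On $G$ we have $[\varphi]\circ\pi=\varphi$. We claim that
\begin{equation}\label{G}
\abs{M\setminus G}+\abs{\bbS^n\setminus\pi(G)}\leq C\cE,\qquad\Big\lvert\int_{\bbS^n}\rho\Big\rvert\leq C(\cE+d).
\end{equation}

Almost every fibre of $\pi$ is finite, with $c$ alternating in sign along it. If such a fibre has more than one point, then the points with $c>0$ are at most twice as many as those with $c<0$, and the latter lie in $\{f\geq\frac12\}$. The area formula gives $\abs{M\setminus G}\leq C\abs{\{f\geq\frac12\}}\leq C\cE$. Hence
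\begin{equation}\label{piG}
\abs{\pi(G)}=\int_Gcr^{-n}=\abs{M}-n\int_G(r-1)+O(\cE).
\end{equation}
By \eqref{Y-small} this is at least $\frac12\abs{\bbS^n}$ if $\eta$ is small. As $[1]=1$ on $\pi(G)$, the Poincar\'e inequality and \eqref{system} yield $\|[1]-1\|_{L^1}\leq C\cE$. The integral of $\abs{[1]}$ over $\bbS^n\setminus\pi(G)$ is at most $C\abs{M\setminus G}$, and so $\abs{\bbS^n\setminus\pi(G)}\leq C\cE$. The last claim in \eqref{G} now follows from \eqref{piG} and $\int_{\bbS^n}\rho=\int_G(r-1)+O(\cE)$.

\emph{Step 4: The linear estimate.} Write $F=F_1+F_2$, where $F_2$ is the push-forward of the term $O(\abs{N})$, restricted to $G\cap\{\abs{N}\leq\la\leq2\}$. Since $\pi$ is injective on $G$, we have $\|F_2\|_{L^2}^2\leq Cd$. The set $U=(M\setminus G)\cup\{\la>2\}$ satisfies $\int_U\la\leq C\cE+2Z$. So \eqref{N} gives
\[
\|F_1\|\leq C\ell,\qquad\ell:=\cE+d+\sqrt{dZ}.
\]
Put $\omega=\sqrt d+\cE$, and let $b$ be given by Lemma~\ref{Korn}. Then $\|V-b^\top\|_{L^1}\leq C\omega$. By \eqref{system}, \eqref{G} and the Poincar\'e inequality, also $\|\rho+\ip{b}{\theta}\|_{L^1}\leq C\omega$. On $G$ we have $\nu-x=V(\theta)-\rho(\theta)\theta+O(f^2)$. By the minimality of $Y$ it follows that
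\begin{equation}\label{Y}
Y\leq\abs{M\setminus G}+\int_G\abs{\nu-x-b}\leq C\omega.
\end{equation}
Since $\|V\|_{L^1}\leq CY$, we also get $\abs{b}\leq C\omega$.

On $G$ we have $r(\la-1)=\La(\theta)+c-r$ and $\abs{c-r}\leq f$. Thus, with $\La_0=\abs{\La+\ip{b}{\theta}}$,
\begin{equation}\label{lambda}
\abs{\la-1}\leq2\big(\La_0(\theta)+\abs{b}+f\big)\ \text{ on }G,\qquad\abs{\{\La_0>y\}}\leq C\left(\frac\ell y+\frac d{y^2}\right).
\end{equation}
Let $\gamma=1-\frac1{2n}$. Then
\[
\int_{\bbS^n}\min(\La_0,1)\leq C\int_0^1\min\left(1,\frac\ell y+\frac d{y^2}\right)dy\leq C(\ell^\gamma+\sqrt d).
\]
Because $(1-\la)_+\leq1$, the estimates \eqref{Z-1}, \eqref{G}, \eqref{Y} and \eqref{lambda} combine to
\begin{equation}\label{Theta}
\Theta:=Y+Z+\sqrt d\leq C\big(\sqrt d+\cE^\gamma+(dZ)^{\frac\gamma2}\big).
\end{equation}
In particular $\Theta\leq C\eta^{\gamma/2}$, by \eqref{Z-1} and \eqref{Y-small}.

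\emph{Step 5: Absorbing the errors.} We have $\abs{\nabla f}\leq\abs{A-\id}\leq\abs{N}+\sqrt n\abs{\la-1}$ and $\abs{H}f\leq nf+\sqrt n\abs{A-\id}$. As $f\leq1$ and $q\leq2$, inequality \eqref{MS} yields
\[
\cE\leq\int_Mf^q\leq C\Theta^q.
\]
Inserting this and $dZ\leq\Theta^3$ into \eqref{Theta}, we obtain
\[
\Theta\leq C\sqrt d+C\Theta^{\gamma q}+C\Theta^{\frac{3\gamma}2}.
\]
Both $\gamma q=\frac{2n-1}{2n-2}$ and $\frac{3\gamma}{2}$ exceed $1$. Since $\Theta\leq C\eta^{\gamma/2}$, we conclude $\Theta\leq C\sqrt d$ for small $\eta$. This proves the second assertion.

It also gives $\ell\leq Cd^p$ with $p=\min(\frac q2,\frac34)>\frac12$. For small $\eta$ we have $\abs{b}\leq\frac1{12}$, and \eqref{lambda} implies the third assertion:
\[
\abs{\{\la<\tfrac12\}}\leq\abs{M\setminus G}+\abs{\{f>\tfrac1{12}\}}+C\abs{\{\La_0>\tfrac1{12}\}}\leq Cd^p.
\]
Finally, $W=\min(r,r^{-n})\theta$ satisfies $\dv W=(n+1)\one_{B_1}$ and $\ip{W}{\nu}\geq1-Cf$. Hence $\abs{E\cap B_1}\geq\abs{B_1}-C\sqrt d$. The isoperimetric inequality gives $\abs{E}\leq\abs{B_1}+Cd$, and the first assertion follows.
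\end{proof}

\section{Proof of Theorem \ref{main} and Theorem \ref{main-2}}\label{sec:proof}

We prove both theorems together, in the notation of Section~\ref{sec:flow}.

\begin{proof}
By scaling, let $R(\Om)=1$. It suffices to prove the estimates with an arbitrary positive $\de\geq\de(\Om)$ in place of the deficit. Lemma~\ref{area} and the isoperimetric inequality give $\abs{\Om}\leq\abs{\Om_0}\leq\abs{B_1}$, so we may assume that $\de\leq\de_0(n)$ is small. Let $\eta$ and $p$ be as in Proposition~\ref{umbilic} and put $\alpha_t=\alpha(e^{-t}\Om_t)$.

\emph{Step 1: We have $\alpha_t\leq\eta/4$ for all $t\geq0$.} By Lemma~\ref{area} this holds for large $t$. Suppose that it holds for all $t\geq s_1$. For almost every $t>s_1$ we have $\abs{\{u=t\}}=0$, and then $\alpha(e^{-t}E_t)\to\alpha_t$ as $i\to\infty$. Proposition~\ref{umbilic} gives $\alpha_t^2\leq C\liminf_i\cD(t)$. By Fatou's lemma and Corollary~\ref{D-bound},
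\begin{equation}\label{alpha}
\int_{s_1}^{s_1+5}\alpha_t^2\,dt\leq C\de.
\end{equation}

Let $0<\tau\leq\frac12$ and $\max(0,s_1-\tau)\leq s\leq s_1$. By \eqref{alpha} there is $t\in[s_1+4,s_1+5]$ with $\alpha_t\leq C\sqrt\de$. Since $\Om_{s+4}\subset\Om_t$, some ball $\cB$ of radius $e^6$ satisfies
\begin{equation}\label{outside}
\abs{e^{-s}\Om_{s+4}\setminus\cB}\leq C\sqrt\de.
\end{equation}
There is also $t'\in(s_1,s_1+\tau)$ with $\alpha_{t'}\leq C\sqrt{\de/\tau}$. Corollary~\ref{short time} now yields
\[
\alpha_s\leq\alpha(e^{-s}\Om_{t'})+\abs{e^{-s}(\Om_{t'}\setminus\Om_s)}\leq C\big(\sqrt{\de/\tau}+\sqrt\tau\big).
\]
Choose first $\tau=\tau(n)$ and then $\de_0(n)$ so that the right hand side is at most $\eta/4$. After finitely many such steps we reach $s=0$.

In particular, \eqref{alpha} and \eqref{outside} hold with $s=s_1=0$. We fix the corresponding ball $\cB$.

\emph{Step 2: Estimate of the speed.} We claim that
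\begin{equation}\label{eikonal}
\int_{\{2\de<v<2\}}\abs{e^vw-1}\leq C\sqrt\de+o(1).
\end{equation}
For fixed small $\sigma>0$ and large $i$ we have $\Om_{t-\sigma}\subset E_t\subset\Om_{t+\sigma}$ for all $t\in[\frac\de2,4]$. By Step 1,
\[
\alpha(e^{-t}E_t)\leq\alpha(e^{-t}\Om_{t-\sigma})+\abs{e^{-t}\Om_{t+\sigma}}-\abs{e^{-t}\Om_{t-\sigma}}\leq\tfrac34\eta+C\sigma\leq\eta.
\]
So for almost every $t\in[\frac\de2,4]$, Proposition~\ref{umbilic} gives
\begin{equation}\label{slices}
\int_{M_t}\abs{e^vw-1}\leq C\big(\cD(t)^{\frac12}+\cD(t)\big),\qquad m(t)\leq C\big(\cD(t)^p+\cD(t)\big).
\end{equation}
On $\{e^vw\geq\frac12,\ v<2\}$ we have $\abs{Dv}\geq1/C$ for large $i$. The contribution of this set to \eqref{eikonal} is therefore at most $C\sqrt\de+o(1)$, by the coarea formula, \eqref{slices} and Corollary~\ref{D-bound}.

It remains to bound the volume of the set where $e^vw<\frac12$. Let $\tau$ run through the numbers $2^{-j}\in[\de,1]$. Choose cut-off functions $\zeta_\tau$ supported in $(\frac\tau2,4\tau)$, with $\zeta_\tau=1$ on $[\tau,2\tau]$ and $\abs{\zeta_\tau'}\leq C/\tau$. With $h=\sqrt\tau$, H\"older's inequality, \eqref{slices} and Corollary~\ref{D-bound} give
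\[
\int_0^4\left(\frac{\zeta_\tau}h+h\abs{\zeta_\tau'}\right)m\,dt\leq\frac{C}{\sqrt\tau}\big(\de^p\tau^{1-p}+\de\big)\leq C\sqrt\de\left(\frac\de\tau\right)^{p-\frac12}
\]
for large $i$. Since $p>\frac12$, the sum over $\tau$ is at most $C\sqrt\de$. The supports of the $\zeta_\tau$ have bounded overlap, so \eqref{S-bound} and \eqref{outside} imply
\[
\sum_\tau\int\zeta_\tau(v)\big(\abs{\mr S}^2+\one_{\cB^c}\big)\leq C\sqrt\de+o(1).
\]
Summing the estimate of Lemma~\ref{speed} over $\tau$ completes the proof of \eqref{eikonal}.

\emph{Step 3: A lower bound for the volume.} Choose $t_0\in(2\de,3\de)$ and $t_1\in(1,2)$ such that the corresponding level sets of $u$ are null sets and, by \eqref{alpha}, $\alpha_{t_1}\leq C\sqrt\de$. Put $\varrho=e^{t_1}$. After a translation,
\begin{equation}\label{t1}
\abs{\Om_{t_1}\sd B_\varrho}\leq C\sqrt\de.
\end{equation}
From \eqref{eikonal}, \eqref{coarea} and Lemma~\ref{area} we obtain
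\begin{align*}
\abs{\Om_{t_1}}-\abs{\Om_{t_0}}&\leq\limsup_{i\to\infty}\int_{\{t_0<v<t_1\}}e^vw+C\sqrt\de\\
&\leq\abs{\bbS^n}\int_{0}^{t_1}e^{(n+1)t}\,dt+C\sqrt\de=\abs{B_\varrho}-\abs{B_1}+C\sqrt\de.
\end{align*}
Corollary~\ref{short time} and \eqref{outside} give $\abs{\Om_{t_0}\setminus\Om_0}\leq C\sqrt\de$. Together with \eqref{t1} this shows
\begin{equation}\label{volume}
\abs{\Om_0}\geq\abs{B_1}-C\sqrt\de.
\end{equation}

\emph{Step 4: The part outside the unit ball.} Let $U=\exp(\min(\max(u,t_0),t_1))$, extended by $e^{t_0}$ to $\Om$. This function is Lipschitz. By \eqref{eikonal} and the lower semicontinuity of convex integrals of the gradient,
\[
\int_{\bbR^{n+1}}(\abs{DU}-1)_+\leq C\sqrt\de.
\]
For $\theta\in\bbS^n$ let $\varrho+g(\theta)$ be the smallest $r\geq\varrho$ with $U(r\theta)=\varrho$, and put
\[
k(\theta)=\int_1^\infty(\abs{DU}(r\theta)-1)_+\,dr.
\]
The points $r\theta$ with $\varrho<r<\varrho+g(\theta)$ lie in $\Om_{t_1}\setminus B_\varrho$. Hence $\int_{\bbS^n}(g+k)\leq C\sqrt\de$.

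If $r\theta\in\Om_0$ and $1<r\leq\varrho$, then $U(r\theta)=e^{t_0}$. For almost every $\theta$, integration along the ray gives
\[
\varrho-e^{t_0}\leq\varrho+g(\theta)-r+k(\theta),
\]
that is, $r\leq e^{t_0}+g(\theta)+k(\theta)$. Therefore
\[
\abs{\Om_0\setminus B_1}\leq C\int_{\bbS^n}(e^{t_0}-1+g+k)+\abs{\Om_{t_1}\setminus B_\varrho}\leq C\sqrt\de.
\]
Using \eqref{volume}, we conclude
\[
\abs{\Om_0\sd B_1}=2\abs{\Om_0\setminus B_1}+\abs{B_1}-\abs{\Om_0}\leq C\sqrt\de.
\]
In view of Theorem~\ref{weak flow}(ii), this proves Theorem~\ref{main-2}.

If $\Om$ is outward minimising, then $R=R(\Om)$ and $\de(\Om)$ is the deficit in \eqref{eq:main}. The last statement of Corollary~\ref{short time} with $\tau=\de$ gives $\abs{\Om_0\setminus\Om}\leq C\sqrt\de$, and Theorem~\ref{main} follows.
\end{proof}

\begin{proof}[Proof of Corollary \ref{main-3}]
The dilates of $\partial\Om$ foliate the exterior of $\Om$, and their unit normal has nonnegative divergence. Hence $\Om$ is outward minimising. Guan/Li \cite{GL} proved that starshaped $k$-convex domains satisfy
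\[
\left(\frac1{\abs{\bbS^n}}\int_{\partial\Om}H_1\right)^{\frac1{n-1}}\leq\left(\frac1{\abs{\bbS^n}}\int_{\partial\Om}H_k\right)^{\frac1{n-k}}.
\]
If $\de_k$ denotes the deficit in the corollary, this says $1+\de(\Om)\leq(1+\de_k)^{\frac{n-1}{n-k}}$. For $\de_k\leq1$ we get $\de(\Om)\leq C\de_k$ and apply Theorem~\ref{main}. For $\de_k>1$ the claim follows from $\abs{\Om}\leq\abs{B}$.
\end{proof}

\end{document}
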